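# Lifting equidistribution of random walks on nilmanifolds, and a conjecture of He, Lakrec and Lindenstrauss

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bekka and Guivarc'h showed that a spectral gap lifts from the maximal torus factor of a nilmanifold to the nilmanifold. We prove that, when the linear part of a random walk has such a gap, equidistribution from each individual starting point also lifts, with exponential rates. This extends the Bourgain–Furman–Lindenstrauss–Mozes theorem to nilmanifolds of every step. We also show that the lifting conjecture of He, Lakrec and Lindenstrauss is false as stated, and prove it for automorphism walks with a corrected irreducibility hypothesis. For symmetric walks the corrected hypothesis is necessary.

## 1. Introduction

### 1.1. Setting

Let $X=N/\Lambda$ be a compact nilmanifold, with $N$ connected and simply connected. Fix a Riemannian metric on $X$ and let $m_X$ be its Haar probability measure. Let $\pi:X\to T=\mathbb R^d/\mathbb Z^d$ be the maximal torus factor. Characters of $T$ are written $e_a$, with $a\in\mathbb Z^d$ a row vector.

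Throughout, $\mu$ is a probability measure on $\mathrm{Aff}(X)=\mathrm{Aut}(X)\ltimes N$ with $\int \mathrm{Lip}(g)^\beta d\mu<\infty$ for some $\beta>0$. Its convolution powers are $\mu^n$. We write $\bar g\in GL_d(\mathbb Z)$ for the linear part of $g$ on $T$. The matrices $\bar g$, for $g\in\operatorname{supp}\mu$, generate a group $\Gamma$, with Zariski closure $\mathbf G$.

Let $\mathcal W$ be the distance between probability measures that is dual to the norm $\|f\|_{\rm Lip}=\|f\|_\infty+\mathrm{Lip}(f)$. A closed subgroup of $T$ has *height at most $h$* if its annihilator is generated by vectors of norm at most $h$.

Following [HLL], a walk by automorphisms satisfies **quantitative equidistribution** $\mathrm{QE}(\lambda)$ if there is $C$ with the following property. Whenever
$$0<t<\tfrac12,\qquad n\ge C\log(1/t),\qquad \mathcal W(\mu^n*\delta_x,m_X)>t,$$
there is $x'$ with $d(x,x')\le e^{-\lambda n}$ such that $\pi(x')$ lies in a proper closed $\Gamma$-invariant subgroup of height at most $t^{-C}$.

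For a finitely supported affine walk, one asks instead for a point $x'$ within $e^{-\lambda n}$ of $x$, and a closed group $H'\subset \mathrm{Aff}(X)$ within $e^{-\lambda n}$ of each element of $\operatorname{supp}\mu$. The set $\pi(H'x')-\pi(x')$ must lie in a proper closed subgroup of height at most $t^{-C}$ that is invariant under the linear parts of $H'$.

The paper [HLL] uses the distances $\mathcal W_\alpha$ dual to Hölder norms. Since $\mathcal W\ll\mathcal W_\alpha\ll\mathcal W^\alpha$, the definition does not depend on $\alpha$.

### 1.2. Previous results

On tori, QE is known for strongly irreducible $\Gamma$, by work of Bourgain–Furman–Lindenstrauss–Mozes [BFLM] and its extensions by He, de Saxcé, Lakrec and Lindenstrauss; see [HLL, Theorems B and C]. He and de Saxcé [HS] treat linear walks with $\mathbf G$ semisimple.

For nilmanifolds, let $Z\subset N$ be an invariant connected rational central subgroup and put $Y=N/Z\Lambda$. Let $e^{-\sigma_{X,Y}}$ be the spectral radius of the walk on $L^2(X)\ominus L^2(Y)$. He, Lakrec and Lindenstrauss [HLL, Theorem 1.1] proved that QE lifts from $Y$ to $X$ provided
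$$\tau_Z<2\sigma_{X,Y},$$
where $\tau_Z$ is the exponential growth rate of the walk on $\mathrm{Aut}(Z)$. This covers Heisenberg nilmanifolds, where $\tau_Z=0$. Their example of a case it does not cover is on the free 2-step nilmanifold with three generators. The same authors have announced a result for 2-step nilmanifolds [La].

Without rates, Cesàro equidistribution is known under semisimplicity or expansion assumptions [BQ, PSS]. The effective results of [BH] concern quotients of simple Lie groups.

**Conjecture** ([HLL, Conjecture 1.2]). *With $Z$ and $Y$ as above, assume:*

1. *$\sigma_{X,Y}>0$;*
2. *no proper affine subnilmanifold invariant under a finite-index subgroup of $\langle\operatorname{supp}\mu\rangle$ maps onto $Y$;*
3. *the walk on $Y$ satisfies $\mathrm{QE}(\lambda)$.*

*Then the walk on $X$ satisfies $\mathrm{QE}(\lambda')$ for all $0<\lambda'<\lambda$.*

### 1.3. New results

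Let $p:X\to Y=N/M\Lambda$ be a factor of the walk, where $M$ is an invariant connected rational normal subgroup. Let $T_Y$ be the maximal torus factor of $Y$. Its character group is $B\cap\mathbb Z^d$ for a $\Gamma$-invariant subspace $B\subset\mathbb Q^d$. We use two conditions.

**(SG)** There is no nonzero invariant subspace of $\mathbb Q^d$ on which $\Gamma$ acts as a virtually abelian group.

**(NS)** No proper subtorus of $T$ that maps onto $T_Y$ is invariant under a normal subgroup $\Gamma_0\lhd\Gamma$ with $\Gamma/\Gamma_0$ amenable.

Condition (SG) is the Bekka–Guivarc'h criterion for a spectral gap. Condition (NS) is vacuous when $Y=T$.

**Theorem A.** *Assume (SG) and (NS). There are $C,c>0$ such that, for every probability measure $\eta$ on $X$ and every $n$,*
$$\mathcal W(\mu^n*\eta,m_X)\le Ce^{-cn}+Ce^{Cn}\,\mathcal W(p_*\eta,m_Y).\tag{1}$$
*Consequently:*

* *(a) $\mu^n*\delta_x\to m_X$ if and only if $\mu^n*\delta_{p(x)}\to m_Y$. The only stationary measure projecting to $m_Y$ is $m_X$.*
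* *(b) Suppose $\mu$ is supported on $\mathrm{Aut}(X)$ or has finite support. Then $\mathrm{QE}(\lambda)$ on $Y$ implies $\mathrm{QE}(\lambda')$ on $X$ for all $0<\lambda'<\lambda$.*

There is no assumption on the step of $N$ or on growth in the centre, and $\mathbf G$ need not be semisimple.

**Theorem B.** *Let $\mu$ be supported on $\mathrm{Aut}(X)$ and satisfy hypotheses 1–3 of the Conjecture.*

* *(a) If (NS) holds, so does the conclusion of the Conjecture. Condition (NS) is automatic if $Z\subset[N,N]$ or if $\mathbf G^\circ$ is perfect.*
* *(b) If $\mu$ is symmetric and (NS) fails, then $\mathrm{QE}(\lambda')$ fails on $X$ for every $\lambda'>0$.*
* *(c) Case (b) occurs on $\mathbb T^4$.*

**Theorem C.** *Let $X$ be any nilmanifold.*

* *(a) Suppose $d\geq2$ and $\Gamma$ is strongly irreducible on $\mathbb R^d$. Suppose $\mu$ is supported on $\mathrm{Aut}(X)$ or has finite support. Then $\mathrm{QE}(\lambda)$ holds for every positive $\lambda$ below the top Lyapunov exponent on $\mathbb R^d$.*
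* *(b) Suppose $\mu$ is supported on $\mathrm{Aut}(X)$ and $\mathbf G^\circ$ is perfect. Then $\mu^n*\delta_x\to m_X$ whenever $\Gamma\pi(x)$ is dense in $T$.*
* *(c) In (b), suppose also that $\mathbf G$ is Zariski connected, that its semisimple quotient has no compact factor, and that $\Gamma$ fixes no nontrivial character. Then $\mathrm{QE}(\lambda)$ holds for some $\lambda>0$.*

Parts (b) and (c) go beyond [HS] even on tori, since $\mathbf G$ may have a unipotent radical. When $T_Y\ne T$, part of the proof is by contradiction and gives no explicit value of $c$.

### 1.4. Method

Bekka and Guivarc'h [BG15, BG21] decompose $L^2(X)$ under the nilpotent group. They pass to high tensor powers, where noncommutativity forces enough decay, and then dominate by permutation representations on characters of $T$.

Section 3 adapts this scheme to singular measures. As in [HLL], we multiply translates of a test function in order to cancel central frequencies. The new point is that, with $k$ factors, noncommutativity gains $e^{-ckn}$, while the number of central frequencies is $O_k(e^{Cn})$ with $C$ independent of $k$.

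Extensions of tori have no commutators to exploit. Sections 4 and 5 treat them by combining the Bekka–Guivarc'h criterion on Grassmannians with a sum-product argument.

## 2. Preliminaries

Call $g$ *$n$-moderate* if its Lipschitz constant is at most $e^{Ln}$, and so are the norms of its linear actions on $T$ and on the last term of the lower central series of $N$. By Markov's inequality, we can fix $L$ so that
$$\mu^n\{g\text{ is not }n\text{-moderate}\}\le e^{-n}\qquad(n\ge1).$$

We use the following theorem [BG15, Theorem 1]: a subgroup of $GL_d(\mathbb Z)$ satisfies (SG) if and only if it has no almost invariant vectors in $\ell^2(\mathbb Z^d\setminus0)$. Equivalently, it has no invariant mean on $\mathbb Z^d\setminus 0$.

Let $\Omega$ be the set of nonzero subspaces $W\subset\mathbb Q^d$ with $W\cap B=0$. These correspond, by taking annihilators, to the proper subtori that map onto $T_Y$.

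**Lemma 1.** *There are $C,\sigma>0$ such that (SG) implies*
$$\mu^n\{g:a\bar g=b\}\le Ce^{-\sigma n}\qquad(a,b\in\mathbb Q^d,\ a\ne0),\tag{2}$$
*and (NS) implies*
$$\mu^n\{g:W\bar g=W'\}\le Ce^{-\sigma n}\qquad(W,W'\in\Omega).\tag{3}$$

*Proof.* Let $\Gamma$ act on a countable set, and let $P$ be the Markov operator on its $\ell^2$ space. If $P$ has spectral radius 1, there are unit vectors $f_j$ and $|z|=1$ with $\|Pf_j-zf_j\|\to0$. Then
$$\langle P|f_j|,|f_j|\rangle\ge|\langle Pf_j,f_j\rangle|\to1.$$
So the $|f_j|$ are almost invariant, and there is an invariant mean. It therefore suffices to exclude invariant means. This proves (2).

Suppose $\Omega$ has an invariant mean. Then so does the set $\Omega'$ of primitive Plücker vectors of its elements, inside $\mathcal L=\bigoplus_r\bigwedge^r\mathbb Z^d$. Let $A\subset\mathcal L\otimes\mathbb Q$ be maximal among invariant subspaces on which $\Gamma$ acts through an amenable group.

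The action on $\mathcal L/(\mathcal L\cap A)$ satisfies (SG). Indeed, if the action on some $A'/A$ were virtually abelian, the image of $\Gamma$ in $GL(A')$ would be abelian-by-amenable, hence amenable.

Thus the nonzero vectors of this quotient carry no invariant mean, and $\Omega'$ must meet $A$. The kernel $\Gamma_0$ of the action on $A$ then fixes an element of $\Omega$, contradicting (NS). ∎

Say that $p:X\to Y$ *lifts* if $\mathcal W(\mu^n*\eta,m_X)\le Ce^{-cn}$, uniformly over all $\eta$ with $p_*\eta=m_Y$.

**Lemma 2.** *If $p$ lifts, then (1) holds. A composition of factor maps that lift also lifts.*

*Proof.* Since $p$ is a submersion of compact connected manifolds, $d(x,p^{-1}y)\ll d(p(x),y)$. By Kantorovich duality, we can couple $x\sim\eta$ and $y\sim m_Y$ so that $\mathbb E\,d(p(x),y)\ll\mathcal W(p_*\eta,m_Y)$.

Move $x$ measurably to a nearest point of $p^{-1}y$. The resulting law $\eta'$ projects to $m_Y$, and
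$$\mathcal W(\mu^n*\eta,\mu^n*\eta')\ll e^{Ln}\mathcal W(p_*\eta,m_Y)+e^{-n}.$$
This gives (1).

For a composition $X\to X'\to Y$, apply (1) for $X\to X'$ to the measure $\mu^{n-k}*\eta$, with $k=\lfloor\varepsilon n\rfloor$ steps and $\varepsilon$ small. ∎

## 3. From the maximal torus to the nilmanifold

### 3.1. Closed orbits

Fix a nilmanifold $G/\Delta$ with a Mal'cev basis. A connected rational subgroup $H$ has *height at most $Q$* if its Lie algebra has a basis whose coordinates are rationals of height at most $Q$. For $Q\ge2$ there are $Q^{O(1)}$ such subgroups. Write $m_H$ for the Haar probability measure on $H\Delta/\Delta$.

We use two results of Green and Tao. The implied constants depend only on the dimension and the degree of the filtration.

* [GT, Theorem 1.16]. Suppose a nilmanifold has a $Q$-rational Mal'cev basis and $(h^j)_{j\le J}$ is not $Q^{-1}$-equidistributed in it, as tested by Lipschitz functions. Then there is a nontrivial horizontal character $\chi$ with $|\chi|\le Q^{O(1)}$ and $\|\chi(h)\|_{\mathbb R/\mathbb Z}\le Q^{O(1)}/J$.
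* [GT, Proposition A.10 and Lemma A.17]. Suppose the ambient basis is $Q$-rational and $G'$ has height at most $Q$. Then $G'/(G'\cap\Delta)$ has a $Q^{O(1)}$-rational Mal'cev basis consisting of vectors of height $Q^{O(1)}$. Restriction to this nilmanifold multiplies Lipschitz norms by at most $Q^{O(1)}$.

**Lemma 3.** *There is $C=C(G/\Delta)$ with the following property. For every $0<\delta<1/2$ and every connected rational subgroup $H$, there is a connected rational subgroup $G'\supset H$ of height at most $\delta^{-C}$ with $\mathcal W(m_H,m_{G'})\le\delta$.*

*Proof.* By Leon Green's theorem, there is $h\in H$ whose powers equidistribute for $m_H$. Start with $G'=G$.

Suppose $G'\supset H$ has height at most $Q$, where $Q\ge1/\delta$, and $\mathcal W(m_H,m_{G'})>\delta$. For every large $J$, the two cited results give a nontrivial horizontal character $\chi$ of $G'$, of size $Q^{O(1)}$, with $\|\chi(h)\|\le Q^{O(1)}/J$.

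There are finitely many such characters, so one of them has $\chi(h)=0$. It therefore vanishes on $H$. Replace $G'$ by $(\ker\chi)^\circ$, which has height $Q^{O(1)}$. The process stops after at most $\dim G$ steps. ∎

### 3.2. Multiple correlations

Assume (SG), and let $N$ have step $s\ge2$. In this section $Z\cong\mathbb R^r$ is the last nontrivial term of the lower central series, with lattice $Z\cap\Lambda\cong\mathbb Z^r$. A function has *frequency* $\xi\in\mathbb Z^r$ if $f(zx)=e^{2\pi i\xi(z)}f(x)$ for $z\in Z$.

**Lemma 4.** *For every $q$ there is $C_q$ with the following property. Let $f_1,\dots,f_q$ have Lipschitz norm at most 1 and nonzero frequencies. Let $g_1,\dots,g_q$ be independent with law $\mu^n$. Then, for $0<\delta<1/2$,*
$$\mathbb P\Big(\Big|\int_X\prod_{i=1}^qf_i(g_ix)\,dm_X\Big|>\delta\Big)\le C_q\,\delta^{-C_q}e^{-\sigma nq/(sd)}.$$

*Proof.* As a map of $X$, we can write $g_i=u_i\theta_i$, with $\theta_i\in\mathrm{Aut}(X)$ and $u_i$ in a fixed compact subset of $N$. To do so, absorb a lattice element into $\theta_i$ as an inner automorphism. This does not change $\bar g_i$.

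The integral equals $\int\Phi\,dm_H$, where
$$H=\{(\theta_1x,\dots,\theta_qx):x\in N\}\subset N^q,\qquad \Phi(x_1,\dots,x_q)=\prod_if_i(u_ix_i).$$
Here $\|\Phi\|_{\rm Lip}=O_q(1)$. If the integral exceeds $\delta$ in absolute value, Lemma 3 gives $G'\supset H$ of height $\delta^{-O_q(1)}$ with $\int\Phi\,dm_{G'}\ne0$.

Let $V'\subset(\mathbb R^d)^q$ be the image of $\mathrm{Lie}(G')$ in the abelianization of $N^q$, and let $\rho$ be its codimension. We claim that
$$\rho\ge q/s.\tag{4}$$

Let $\xi_i$ be the frequency of $f_i$. The formula
$$\omega_i(v_1,\dots,v_s)=\xi_i([v_1,[v_2,\dots,v_s]])$$
defines a nonzero $s$-linear form on $\mathbb R^d$. Since $\int\Phi\,dm_{G'}\neq0$, the functional $(\xi_1,\dots,\xi_q)$ vanishes on $\mathrm{Lie}(G'\cap Z^q)$. Hence $\omega_1\oplus\dots\oplus\omega_q$ vanishes on $(V')^s$. (Compare [Le, Theorem 3]. What follows is a version of Tao's slice-rank bound for diagonal tensors.)

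Choose vectors with $\omega_i(v_{1i},\dots,v_{si})=1$, and put
$$U_j=\{t\in\mathbb R^q:(t_iv_{ji})_i\in V'\}.$$
Each $U_j$ has codimension at most $\rho$, and $\sum_i\prod_jt^{(j)}_i=0$ whenever $t^{(j)}\in U_j$ for all $j$.

For $j\ge3$, fix $t^{(j)}\in U_j$ with at most $\rho$ zero coordinates. What remains is a diagonal bilinear form in $t^{(1)},t^{(2)}$ of rank at least $q-(s-2)\rho$. It vanishes on $U_1\times U_2$, so its rank is at most $2\rho$. This proves (4).

Now fix one of the $\delta^{-O_q(1)}$ possible spaces $V'$. Its annihilator is rational and has dimension at least $q/s$. So for at least $q/(sd)$ indices $i$, the annihilator contains a rational vector $(a_1,\dots,a_i,0,\dots,0)$ with $a_i\ne0$.

For each such index, $H\subset G'$ forces
$$a_i\bar g_i=-\sum_{j<i}a_j\bar g_j.$$
By (2), this has probability at most $Ce^{-\sigma n}$ conditionally on $g_1,\dots,g_{i-1}$. Multiply these bounds and sum over $V'$. ∎

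### 3.3. Lifting

**Proposition 5.** *Under (SG), the map $X\to T$ lifts.*

*Proof.* By Lemma 2 and induction on $s$, it suffices to treat $X\to X'=N/Z\Lambda$. Let $\eta$ project to $m_{X'}$.

First let $f$ have Lipschitz norm at most 1 and frequency $\xi\ne0$. Let $\nu$ be the restriction of $\mu^n$ to the $n$-moderate elements, and put $F(x)=\int f(gx)\,d\nu(g)$.

Fix $k$. The product $\prod_{i\le k}f\circ g_i$ has frequency $\xi\circ\sum_i g_i|_Z$. The matrix $\sum_i g_i|_Z$ is integral, so this frequency takes $O_k(e^{Lr^2n})$ values. Grouping tuples by frequency gives
$$F^k=\sum_\zeta F_\zeta .$$
Let $p_\zeta$ be the $\nu^{\otimes k}$-mass of the tuples of frequency $\zeta$. Then $\sum p_\zeta\le1$.

Each $|F_\zeta|$ is $Z$-invariant, so it has the same integral for $\eta$ as for $m_X$. Therefore
$$\Big|\int F\,d\eta\Big|^k\le\sum_\zeta\int|F_\zeta|\,d\eta\le\sum_\zeta\|F_\zeta\|_{L^2(m_X)}.$$
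Expand the square and apply Lemma 4 to $k$ copies of $f$ and $k$ copies of $\bar f$:
$$\|F_\zeta\|_2^2\le\delta p_\zeta^2+C_{2k}\delta^{-C_{2k}}e^{-2\sigma nk/(sd)}.$$
It follows that
$$\Big|\int F\,d\eta\Big|^k\ll_k\delta^{1/2}+\delta^{-C_{2k}}e^{(Lr^2-\sigma k/(sd))n}.$$
Choose $k$ with $\sigma k/(sd)\ge Lr^2+2$, and then take $\delta=e^{-n/C_{2k}}$. We obtain $|\int f\,d(\mu^n*\eta)|\ll e^{-c_1n}$ for some $c_1>0$, uniformly in $f,\xi,\eta$.

Now let $f$ be any function with $\|f\|_{\rm Lip}\le1$. Convolve it along $Z/(Z\cap\Lambda)$ with the Fejér kernel of degree $Q$. This changes $f$ by $O(Q^{-1/2})$ and gives a sum of $O(Q^r)$ functions, each with a single frequency and Lipschitz norm $O(1)$. The term of frequency zero has the same integral for $\mu^n*\eta$ as for $m_X$. Taking $Q=\lceil e^{c_1n/(2r)}\rceil$ finishes the proof. ∎

## 4. A sum-product lemma

We work in an ultrapower ${}^*\mathbb Q$. An *internal* set is an ultraproduct of sets. By Łoś's theorem, counting arguments and induction apply to internal sets.

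Fix an infinite positive integer $R\in{}^*\mathbb Z$. Call an element of ${}^*\mathbb Z$ *polynomial* if its absolute value is at most $R^C$ for some standard $C$. Let $\mathbb K\subset{}^*\mathbb Q$ be the field of quotients of polynomial integers.

An internal set $\Pi\subset\mathbb K^w$ is *tame* if
$$q\Pi\subset{}^*\mathbb Z^w\cap[-R^C,R^C]^w$$
for some polynomial $q\neq0$ and some standard $C$. Tameness is preserved by $\mathbb K$-linear maps, so it makes sense in any finite-dimensional $\mathbb K$-space.

The next proof is modelled on the argument of Edgar and Miller for Borel subrings of $\mathbb R$ [EM].

**Lemma 6.** *Let $E$ be a finite-dimensional unital $\mathbb K$-algebra, and let $F\subset E$ be a subring that is a field and contains $1_E$. Suppose $F$ contains a tame set $\Pi$ with $|\Pi|\ge R^c$ for a standard $c>0$. Then $\mathbb K\subset F$.*

*Proof.* Identify $E$ with $\mathbb K^w$. There are a polynomial $q\ne0$ and a standard integer $C$ such that $qx\xi$ is an integer vector of sup norm at most $R^C|\xi|$, for all $x\in\Pi$ and all integer vectors $\xi\in E$. Put $Q=R^{C+3}$, and choose a standard $k$ with $|\Pi|^k\ge Q^w$.

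Choose $\xi_1,\dots,\xi_k$ independently and uniformly in $\{1,\dots,Q\}^w$. Nonzero elements of $\Pi-\Pi$ are invertible. So for distinct $x,x'\in\Pi^k$, the equality $\sum x_i\xi_i=\sum x_i'\xi_i$ has probability at most $Q^{-w}$. By averaging and Cauchy–Schwarz, we can fix the $\xi_i$ so that
$$S=\Pi\xi_1+\dots+\Pi\xi_k\quad\text{satisfies}\quad|S|\ge Q^w/2.$$

For any integer $0\le j\le R$, counting lattice points gives
$$|S+jS|\le(R^{C+2}Q)^w<|S|^2.$$
Hence there are $x_i,y_i\in\Pi-\Pi$ with
$$j\sum_iy_i\xi_i=\sum_ix_i\xi_i,\qquad\sum_iy_i\xi_i\ne0.\tag{5}$$

Choose a basis $(\beta_t)$ of the left $F$-vector space $\sum_iF\xi_i$, and write $\xi_i=\sum_tc_{it}\beta_t$ with $c_{it}\in F$. The finite union
$$\Pi'=\bigcup_t\sum_i(\Pi-\Pi)c_{it}$$
is an internal subset of $F$, and it does not depend on $j$.

If $j\in F$, comparing coefficients in (5) gives $x,y\in\Pi'$ with $y\ne0$ and $jy=x$. Conversely, any such equation implies $j\in F$. Therefore
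$$\{j\in{}^*\mathbb Z:\ 0\le j\le R,\ j\in F\}$$
is internal. It contains 0 and is closed under $j\mapsto j+1$ for $j<R$. By internal induction, it contains every integer from $0$ to $R$.

Expansion in base $R$ now puts every polynomial integer in $F$. Hence $\mathbb K\subset F$. ∎

## 5. Extensions of tori

In this section $\mu$ denotes the law of $\bar g$ on $\Gamma$.

**Proposition 7.** *Assume (SG) and (NS). There is $c>0$ such that, for all large $n$, all $a\in\mathbb Z^d$ with $0<|a|\le e^n$, and all probability measures $\eta$ on $T$ projecting to $m_{T_Y}$,*
$$\int|\hat\eta(ag)|\,d\mu^n(g)\le e^{-cn}.$$

Write $kH$ for the $k$-fold sumset of $H$. A *$K$-approximate group* is a finite symmetric set $H\ni0$ such that $2H$ is covered by $K$ translates of $H$. We use three standard facts; see [TV, Chapter 2].

* **(F1)** The intersection of a translate of $H$ with a coset of a subgroup $V$ lies in a translate of $2H\cap V$.
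* **(F2)** (Ruzsa covering.) If $|S+S'|\le K|S'|$, then $S$ is covered by $K$ translates of $S'-S'$.
* **(F3)** (Balog–Szemerédi–Gowers.) Suppose $U$ has at least $|U|^3/K$ additive quadruples, where $K\ge2$. Then there are a $K^{O(1)}$-approximate group $H$ and a point $x$ with $|H|\le K^{O(1)}|U|$ and $|U\cap(x+H)|\ge K^{-O(1)}|U|$.

*Proof of Proposition 7.* Suppose the proposition fails. Along a sequence $n\to\infty$, there are then $a$ and $\eta$, depending on $n$, with
$$\int|\hat\eta(ag)|\,d\mu^n(g)=e^{-o(n)}.$$

Call $H\subset\mathbb Z^d$ *$(n',K)$-admissible* if it is a $K$-approximate group and
$$|2H\cap B|\le K,\qquad \mu^{n'}\{g:ag\in x+H\}\ge1/K\ \text{ for some }x.$$

### Step 1. An admissible set exists

We find an $(n,e^{o(n)})$-admissible set of size $e^{O(n)}$. The argument follows the proof of the asymmetric Balog–Szemerédi–Gowers theorem [TV, §2.6].

Put $\mathrm{Spec}(\delta)=\{b:|\hat\eta(b)|\ge\delta\}$. It has two properties.

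First, the characters in a coset of $B$ are orthonormal in $L^2(\eta)$. By Bessel's inequality, each coset of $B$ contains at most $\delta^{-2}$ elements of $\mathrm{Spec}(\delta)$.

Second, let $b,b'$ be independent and uniform in a finite subset of $\mathrm{Spec}(\delta)$. For suitable phases $c_b$,
$$\delta^2\le\int|\mathbb E\,c_be_b|^2d\eta\le\mathbb E\,|\hat\eta(b-b')|.$$
So $b-b'\in\mathrm{Spec}(\delta^2/2)$ with probability at least $\delta^2/2$.

We also use a pigeonhole fact. A measure that gives mass $\delta$ to a finite set $S$ dominates $\delta/(1+\log|S|)$ times the uniform probability measure on some nonempty subset of $S$. To see this, order the atoms by size and compare with the harmonic series.

Let $\nu$ be the law of $ag$ for $g\sim\mu^n$. For some $\delta_0=e^{-o(n)}$, it gives mass at least $\delta_0$ to $\mathrm{Spec}(\delta_0)\cap\{|b|\le e^{(L+1)n}\}$. Put $\delta_{j+1}=\delta_j^2/2$.

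For any $J\le n$, the preceding facts give sets $U_j\subset\mathrm{Spec}(\delta_j)$, $0\le j\le J$, contained in boxes of radius $2^je^{(L+1)n}$. These boxes have at most $e^{C_1n}$ points. Writing $u_j$ for the uniform measure on $U_j$ and $\check u_j$ for its reflection, we have
$$\nu\ge\kappa u_0,\qquad u_j*\check u_j\ge\kappa u_{j+1},\qquad\text{where }\kappa=\delta_J/(1+C_1n).\tag{6}$$

Let $J\to\infty$ so slowly that $\kappa^{J+1}=e^{-o(n)}$. For some $j<J$ we have $|U_{j+1}|\le e^{C_1n/J}|U_j|$. Then (6) gives
$$\|u_j*\check u_j\|_2^2\ge e^{-o(n)}/|U_j|.$$
By (F3), there is an $e^{o(n)}$-approximate group $H$ with $|H|\le e^{o(n)}|U_j|$ and $u_j(x+H)\ge e^{-o(n)}$ for some $x$.

By (6), $\sup_xu_i(x+H)\ge\kappa\sup_xu_{i+1}(x+H)$ for each $i$. Hence $\sup_x\nu(x+H)\ge e^{-o(n)}$.

Finally, the Bessel bound shows that $H$ meets at least $e^{-o(n)}|H|$ cosets of $B$. Choose one point of $H$ in each and add $2H\cap B$ to it. The resulting sets are disjoint subsets of $3H$. So $|2H\cap B|\le e^{o(n)}$, as required.

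### Step 2. Approximate invariance under many matrices

Take $K=e^{o(n)}$, with $K\ge n$, for which Step 1 gives an $(n,K)$-admissible set. For a new parameter $J$, put
$$\ell=\lfloor n/(2J)\rfloor,\qquad n_j=n-j\ell,\qquad K_j=K^{6^j}.$$
Let $J\to\infty$ so slowly that $\log K_J=o(\ell)$.

Suppose $j<J$ and $H$ is $(n_j,K_j)$-admissible, with translate $x+H$. Put $\mathcal E_\gamma=\{g:ag\gamma\in x+H\}$. By Cauchy–Schwarz,
$$\iint\mu^{n_{j+1}}(\mathcal E_\gamma\cap\mathcal E_{\gamma'})\,d\mu^\ell(\gamma)\,d\mu^\ell(\gamma')\ge K_j^{-2}.$$
Discarding the elements that are not $\ell$-moderate costs at most $2e^{-\ell}$. So there are an $\ell$-moderate $\gamma_0\in\Gamma$ and a set $A\subset\Gamma$ of $\ell$-moderate elements with
$$\mu^\ell(A)\ge\tfrac14K_j^{-2},\qquad \mu^{n_{j+1}}(\mathcal E_\gamma\cap\mathcal E_{\gamma_0})\ge\tfrac14K_j^{-2}\quad(\gamma\in A).$$

For $\gamma\in A$, put $H_\gamma=(2H)\gamma^{-1}\cap(2H)\gamma_0^{-1}$. Every set of the form $(y+H\gamma^{-1})\cap(y'+H\gamma_0^{-1})$ lies in a translate of $H_\gamma$. Also, $4H$ is covered by $K_j^3$ translates of $H$. It follows that:

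* $H_\gamma$ is a $K_j^6$-approximate group;
* $ag$ lies in a single translate of $H_\gamma$ for all $g\in\mathcal E_\gamma\cap\mathcal E_{\gamma_0}$;
* $|2H_\gamma\cap B|\le|4H\cap B|\le K_j^4$, by (F1) and the invariance of $B$.

Thus $H_\gamma$ is $(n_{j+1},K_{j+1})$-admissible.

Let $h_j$ be the least size of an $(n_j,K_j)$-admissible set. We have just shown that it is defined for all $j\le J$. Since $h_0\le e^{O(n)}$ and $h_J\ge1$, some $j<J$ satisfies $h_{j+1}\ge e^{-o(n)}h_j$.

Fix this $j$, an admissible $H$ of size $h_j$, and the corresponding $\gamma_0$ and $A$. By (2) and $n_j\ge n/2$, we have $|H|\ge e^{\sigma n/3}$. Put $D=\gamma_0^{-1}A$. Its elements are integer matrices of norm $e^{O(\ell)}$. For large $n$:

* **(D1)** For $r\in D$, the set $Hr$ is covered by $e^{o(n)}$ translates of $H$, uniformly in $r$.
* **(D2)** $|vD|\ge e^{\sigma\ell/2}$ for every nonzero $v\in\mathbb Q^d$.
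* **(D3)** Every nonzero subspace of $\mathbb Q^d$ preserved by $D$ meets $B$ nontrivially.

For (D1), let $r=\gamma_0^{-1}\gamma$ and $S=H_\gamma\gamma=2H\cap(2H)r$. Then $|S|\ge h_{j+1}\ge e^{-o(n)}|H|$, while $|Hr+S|\le|3H|$. By (F2), $Hr$ is covered by $e^{o(n)}$ translates of $S-S\subset4H$.

Since $\mu^\ell(A)=e^{-o(\ell)}$, (D2) follows from (2). If $D$ preserved some $W\in\Omega$, every $\gamma\in A$ would map $W\gamma_0^{-1}$ to $W$. This contradicts (3) and proves (D3).

### Step 3. The ring of approximate symmetries

Pass to the ultraproduct along our sequence, keeping the names $n,\ell,H,D,B$. Call an internal set $S$ *small* if $|S|\le e^{\varepsilon n}$ for every standard $\varepsilon>0$. Write $S\preceq S'$ if $S$ is covered by a small set of translates of $S'$. Thus $2H\cap B$ is small and $H$ is not.

A *submodule* will mean a ${}^*\mathbb Q$-subspace of ${}^*\mathbb Q^d$ preserved by $D$. All subspaces are internal, and (D1)–(D3) transfer.

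Choose a submodule $V$ of least dimension such that $H'=2H\cap V$ is not small. By (F1) and minimality:

> $(*)$ Let $S\preceq H$ be internal. If $S\subset V$, then $S\preceq H'$. If $S$ lies in a coset of a proper submodule of $V$, then $S$ is small.

In particular, $2H'\preceq H'$, and $H'r\preceq H'$ for all $r\in D$.

Define $\mathbb K$ as in Section 4, with $R=\lceil e^\ell\rceil$. Let $E\subset\mathrm{End}(V)$ be the unital $\mathbb K$-algebra generated by $D|_V$. It is a quotient of a subalgebra of $M_d(\mathbb K)$, so it is finite-dimensional. The set $D|_V$ is tame, and by (D2) it has at least $R^{\sigma/3}$ elements.

As in the sum-product arguments of Bourgain, Katz and Tao, consider
$$\mathcal O=\{r\in E:H'r\preceq H'\}.$$
Because $H'$ is symmetric and $2H'\preceq H'$, this is a unital subring of $E$. It contains $D|_V$.

*Claim: for every nonzero two-sided ideal $I$ of $\mathcal O$, the span $VI$ equals $V$.*

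The common kernel $V_0$ of the elements of $I$ is a proper submodule of $V$. It is the common kernel of finitely many $r_1,\dots,r_t\in I$. By $(*)$, the largest fibre of the map $v\mapsto(vr_1,\dots,vr_t)$ on $H'$ is small. So some $H'r_i$ is not small. But $H'r_i\preceq H$, and $H'r_i$ lies in the submodule $VI$. By $(*)$ again, $VI=V$. This proves the claim.

The claim shows that the product of two nonzero ideals is nonzero. That is, $\mathcal O$ is a prime ring.

Next, the centre $F$ of $\mathcal O$ is a field. Let $0\neq z\in F$. The claim for $I=z\mathcal O$ shows that $z$ is invertible on $V$. Since $E$ is finite-dimensional, $z^{-1}\in E$. We have $H'+H'z\preceq H'$ and $|H'z|=|H'|$. So (F2) gives $H'\preceq(2H')z\preceq H'z$. Applying $z^{-1}$ shows that $z^{-1}\in\mathcal O$.

We now use Posner's theorem [MR, 13.6.5]: if a prime ring satisfies a polynomial identity, then inverting its nonzero central elements gives a finite-dimensional central simple algebra over the fraction field of its centre. The ring $\mathcal O$ consists of matrices over a field, so it satisfies a polynomial identity. Hence $\mathcal O$ is itself a finite-dimensional central simple $F$-algebra.

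### Step 4. The contradiction

Let $\phi_1,\dots,\phi_t:\mathcal O\to F$ be the coordinates in an $F$-basis. Every $F$-linear endomorphism of a central simple $F$-algebra has the form $x\mapsto\sum_ib_ixc_i$. So each $\phi_j$ extends to a $\mathbb K$-linear map $E\to E$.

The sets $\phi_j(D|_V)$ are therefore tame subsets of $F$. One of them has at least $R^{\sigma/(3t)}$ elements. Lemma 6 gives $\mathbb K\subset F$, and hence $\mathcal O=E$.

So $E$ is a simple finite-dimensional $\mathbb K$-algebra. In characteristic zero, this implies that $E\otimes_{\mathbb K}{}^*\mathbb Q$ is semisimple. Thus $V$ is a sum of minimal submodules.

By (D3), each minimal submodule meets the submodule $B$ nontrivially, and so lies in $B$. Hence $V\subset B$. Then $H'\subset2H\cap B$ is small, contradicting the choice of $V$. ∎

## 6. Proofs of the theorems

### Proof of Theorem A

Translations change Fourier coefficients only by phases. So, on $T$,
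$$|\widehat{\mu^n*\eta}(a)|\le\int|\hat\eta(a\bar g)|\,d\mu^n(g).$$
Proposition 7 and Fejér approximation show that $T\to T_Y$ lifts. By Proposition 5 and Lemma 2, $X\to T_Y$ lifts. In particular $X\to Y$ lifts, and Lemma 2 gives (1).

For (a), suppose the projected walk equidistributes. Then (1) gives $\limsup_n\mathcal W(\mu^{k+n}*\delta_x,m_X)\le Ce^{-ck}$ for every $k$. The converse is clear. For the statement on stationary measures, apply (1) to such a measure.

For (b), suppose $\mathcal W(\mu^n*\delta_x,m_X)>t$ and $n\ge C'\log(1/t)$, with $C'$ large. Choose $k=O(\log(1/t))$ with $Ce^{-ck}\le t/2$. By (1),
$$\mathcal W(\mu^{n-k}*\delta_{p(x)},m_Y)>t^{O(1)}.$$
Now QE on $Y$ provides a point $y'$ within $e^{-\lambda(n-k)}$ of $p(x)$, and a proper invariant subgroup of $T_Y$ of height $t^{-O(1)}$. Lift $y'$ to $x'$ with $d(x,x')\ll e^{-\lambda(n-k)}$. For large $C'$ this distance is at most $e^{-\lambda'n}$. The preimage of the subgroup in $T$ is proper, invariant and of height $t^{-O(1)}$.

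In the affine case, QE also provides a group $H'\subset\mathrm{Aff}(Y)$. Since $\mathrm{Aut}(Y)$ is discrete, the image of each $g\in\operatorname{supp}\mu$ differs from an element of $H'$ by a translation of size $O(e^{-\lambda(n-k)})$. Lift these translations to translations of comparable size in $N$, and perturb the elements $g$ by them. The closed group generated by the perturbed elements projects into $H'$ and has the required properties. ∎

### Two further observations

For an automorphism walk, put $Pf(x)=\int f(gx)\,d\mu(g)$.

**Lemma 8.** *Suppose an automorphism walk satisfies $\mathrm{QE}(\lambda)$. Let $S\subset T$ be a subtorus contained in no proper closed $\Gamma$-invariant subgroup. Then $\int_S|P^ne_a|\,dm_S$ decays exponentially for each $a\ne0$.*

*Proof.* Put $t=e^{-\varepsilon n}$, with $\varepsilon$ small. Suppose $|P^ne_a(y)|>t\|e_a\circ\pi\|_{\rm Lip}$. Apply QE at a point above $y$. The resulting subgroup does not contain $S$. So there is a character $b$, nontrivial on $S$, with
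$$|b|\le t^{-C},\qquad\|b\cdot y\|_{\mathbb R/\mathbb Z}\ll t^{-C}e^{-\lambda n}.$$
The set of $y\in S$ that admit such a $b$ has measure $O(t^{-C(d+1)}e^{-\lambda n})$. This is exponentially small when $\varepsilon$ is small. ∎

**Lemma 9.** *Suppose $\mathbf G^\circ$ is perfect, and let $\Gamma_0\lhd\Gamma$ have amenable quotient. Then the Zariski closure $\mathbf G_0$ of $\Gamma_0$ contains $\mathbf G^\circ$.*

*Proof.* The algebraic group $\mathbf G/\mathbf G_0$ has a Zariski-dense amenable subgroup. By the Tits alternative, it is virtually solvable. So the connected perfect group $\mathbf G^\circ$ has trivial image in it. ∎

### Proof of Theorem B

We first record a consequence of hypothesis 2. If a subtorus $S\subset T$ maps onto $T_Y$, then the subnilmanifold $\pi^{-1}(S)$ maps onto $Y$. Hence:

> $(**)$ No proper subtorus that maps onto $T_Y$ is invariant under a finite-index subgroup of $\Gamma$.

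**(a)** By Theorem A, it suffices to prove (SG). Suppose it fails. Choose an irreducible invariant subspace $W\subset\mathbb Q^d$ with virtually abelian action, and $0\ne a\in W\cap\mathbb Z^d$.

Given $\varepsilon>0$, take a finite set $A\subset\Gamma$ with $\mu\{\bar g\in A\}\ge e^{-\varepsilon}$. The size of $aA^n$ grows polynomially. By Cauchy–Schwarz,
$$\|P^ne_a\|_2^2=\sum_b\mu^n\{a\bar g=b\}^2\ge e^{-2\varepsilon n}/|aA^n|.$$
So $\|P^ne_a\|_2=e^{-o(n)}$.

If $W\cap B=0$, then $e_a\circ\pi$ is orthogonal to $L^2(Y)$, which contradicts hypothesis 1. Otherwise $W\subset B$. This contradicts Lemma 8, applied on $Y$ with $S=T_Y$. Thus (SG) holds.

If $Z\subset[N,N]$, then $T_Y=T$ and (NS) is vacuous. If $\mathbf G^\circ$ is perfect, (NS) follows from Lemma 9 and $(**)$.

**(b)** Let $S$ and $\Gamma_0$ violate (NS), and let $a\ne0$ annihilate $S$. By Kesten's theorem for the amenable group $\Gamma/\Gamma_0$,
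$$\int_SP^{2n}e_a\,dm_S=\mu^{2n}\{a\bar g\text{ annihilates }S\}\ge\mu^{2n}\{\bar g\in\Gamma_0\}=e^{-o(n)}.$$
The subtorus $S$ lies in no proper closed invariant subgroup, because the identity component of such a subgroup would violate $(**)$. By Lemma 8, QE fails on $X$.

**(c)** Let $X=\mathbb T^2\times\mathbb T^2$, and let $Y$ be the first factor. Let $\mu$ be the law of
$$(y,z)\mapsto(gy,\ g(z+jy)).$$
Here $g$ is uniform on a finite symmetric generating set of $SL_2(\mathbb Z)$, and $j$ is independent and uniform on $\{-1,0,1\}$. Then $\mu$ is symmetric and $\Gamma=SL_2(\mathbb Z)\times\mathbb Z$.

Every nonzero invariant space of characters is a sum of two-dimensional standard representations of $SL_2(\mathbb Z)$. So (SG) holds, and the proof of Lemma 1 gives hypothesis 1.

A finite-index subgroup of $\Gamma$ is Zariski dense in $SL_2\times\mathbb G_a$. Its only invariant subspaces are $0$, $0\times\mathbb R^2$ and $\mathbb R^4$. This gives hypothesis 2. Hypothesis 3 is the torus theorem of [BFLM], in the form [HLL, Theorem B].

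However, $\mathbb T^2\times0$ is invariant under $\Gamma_0=SL_2(\mathbb Z)$, and $\Gamma/\Gamma_0\cong\mathbb Z$. So (NS) fails. ∎

### Proof of Theorem C

**(a)** Strong irreducibility implies (SG). Otherwise a finite-index abelian subgroup of $\Gamma$ would be irreducible on $\mathbb R^d$. This forces $d=2$ and makes the subgroup a discrete group of rotations. Then $\Gamma$ is finite, a contradiction.

By [HLL, Theorems B and C], the walk on $T$ satisfies $\mathrm{QE}(\lambda)$ for every positive $\lambda$ below the top Lyapunov exponent. Apply Theorem A(b) with $Y=T$.

**(b)** Let $B\subset\mathbb Q^d$ be the space of row vectors fixed by the unipotent radical $\mathbf U$ of $\mathbf G$. Let $Y$ be the factor torus with character group $B\cap\mathbb Z^d$. The group $\mathbf G$ acts on $B$ through a semisimple group.

Let $\Gamma_0\lhd\Gamma$ have amenable quotient. By Lemma 9, every nonzero $\Gamma_0$-invariant subspace of $\mathbb Q^d$ is $\mathbf U$-invariant. It therefore meets $B$ nontrivially. This proves (NS).

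Since $\mathbf G^\circ$ is perfect, a virtually abelian action of $\Gamma$ on an invariant subspace has finite image. If that subspace is nonzero, no orbit in $T$ is dense. So the hypothesis on $x$ implies (SG).

He and de Saxcé prove that a linear walk on a torus, with semisimple Zariski closure and an exponential moment, equidistributes from every point that lies in no proper closed invariant set [HS, Corollary 1.4]. Apply this on $Y$, and then apply Theorem A(a).

**(c)** Keep the same $Y$. Since $\mathbf G$ is connected and perfect, a virtually abelian action on an invariant subspace is trivial. There is no nontrivial fixed character, so (SG) holds. The hypotheses also imply that the semisimple action on $B\otimes\mathbb R$ has no nonzero submodule with relatively compact image.

In this situation, [HS, Theorem 1.1] gives $C,\lambda>0$ with the following property. Suppose $a\neq0$ is a character of $Y$, $0<t<1/2$, and
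$$|\widehat{\mu^n*\delta_y}(a)|\ge t,\qquad n\ge C\log(|a|/t).$$
Then, for some $1\le q\le(|a|/t)^C$, the point $y$ lies within $e^{-\lambda n}$ of the common kernel of the characters $qa\gamma$, $\gamma\in\Gamma$.

This kernel is a proper closed invariant subgroup. The $\mathbb Z$-span of $\Gamma$ in $M_d(\mathbb Z)$ is finitely generated, so its height is $O(q|a|)$. Fejér approximation now gives $\mathrm{QE}(\lambda)$ on $Y$, and Theorem A(b) completes the proof. ∎
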